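# Loomis–Whitney inequalities on all nilpotent Lie groups, and endpoint estimates for averages over analytic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mao and Zhang proved a Loomis–Whitney inequality, with one tuple of exponents, on the Reiter–Heisenberg groups. We determine all exponents for which such an inequality holds, on every simply connected nilpotent Lie group and for every finite set of generators. The same argument gives the strong-type endpoint of the Tao–Wright theorem for real-analytic families of curves, and a multilinear version of it. On the Reiter–Heisenberg groups we also improve the explicit constant.

## 1. Results

Let $X_1,\dots,X_n$ be nonvanishing vector fields in dimension $d\ge2$. Let $\pi_j$ be a submersion whose fibres are the integral curves of $X_j$. For $c\in[0,1]^n$ we study the inequality

$$\int_U\prod_{j=1}^n f_j(\pi_j x)\,dx\le C\prod_{j=1}^n\|f_j\|_{1/c_j},\qquad f_j\ge0. \tag{LW}$$

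For a word $w=(i_1,\dots,i_r)$ put $X_w=[X_{i_1},[\dots,[X_{i_{r-1}},X_{i_r}]]]$ and $\deg w=e_{i_1}+\dots+e_{i_r}\in\mathbb Z^n$. With $0$ as base point, define

$$\mathcal D=\{\deg w_1+\dots+\deg w_d:\ X_{w_1}(0),\dots,X_{w_d}(0)\text{ is a basis}\}.$$

Write $|b|=\sum_j b_j$ and $c(b)=b/(|b|-1)$.

### Previous results

Inequality (LW) was proved on the Heisenberg groups by Fässler and Pinamonti [FP], on corank-one Carnot groups by Zhang [Z], and on the Reiter–Heisenberg groups by Mao and Zhang [MZ]. Huang [H] found the full range of exponents on the Heisenberg groups, also for coordinate projections with higher-dimensional fibres.

Locally, for smooth $\pi_j$, the problem is governed by the Newton polyhedron

$$\mathcal N=\operatorname{conv}\mathcal D+[0,\infty)^n.$$

The case $|c|\le1$ follows from Hölder's inequality. Tao and Wright [TW] for $n=2$, and Stovall [S1] for all $n$, proved (LW) for $c=c(b)$ with $b$ in the interior of $\mathcal N$. They also showed that it fails, even for indicator functions, when $b\notin\mathcal N$. All global inequalities on Carnot groups lie on the boundary of $\mathcal N$, which these theorems leave open; compare [MZ, Remark 1].

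On the boundary, Gressman [Gr] proved restricted weak-type bounds when $n=2$ and the fields generate a nilpotent Lie algebra. Stovall [S2] notes that this extends to all $n$. Christ, Dendrinos, Stovall and Street [CDSS] proved strong-type bounds, with optimal weights, for $n=2$ under nilpotency and polynomiality hypotheses.

### New results

**Theorem 1.** *Let $G$ be a connected, simply connected nilpotent Lie group of dimension $d\ge2$. Let $X_1,\dots,X_n$ be nonzero left-invariant fields generating its Lie algebra, and let $\pi_j:G\to G/\exp(\mathbb RX_j)$ be the quotient maps. Give all these spaces their invariant measures. Then (LW) holds on $U=G$ with a finite constant if and only if $c=c(b)$ for some $b\in\operatorname{conv}\mathcal D$.*

Suppose $G$ is a Carnot group of homogeneous dimension $Q$ and the $X_j$ are a basis of its first layer. Then $|b|=Q$ on $\mathcal D$, and in step two the $\pi_j$ are the projections of [FP, Z, MZ]. So every Carnot group, of any step, satisfies a Loomis–Whitney inequality. For example, on a free nilpotent group of rank $n$ there is exactly one admissible tuple, $1/c_j=n(Q-1)/Q$.

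**Theorem 2.** *Let $\pi_1,\dots,\pi_n$ be real-analytic submersions from a neighbourhood of $0\in\mathbb R^d$ to $\mathbb R^{d-1}$. There is a neighbourhood $U$ of $0$ such that the following hold for every $b$ in the closed polyhedron $\mathcal N$, with $c=c(b)$.*

*(a) Inequality (LW) holds for indicator functions.*

*(b) Inequality (LW) holds for all $f_j\ge0$ under either of these hypotheses:*

- *(i) $n=2$ and $d\ge3$;*
- *(ii) for each $j$, $X_j(0)\notin\operatorname{span}\{X_w(0): w\text{ does not contain }j\}$.*

Case (i) is the strong-type endpoint of the Tao–Wright theorem for analytic curves, with no nilpotency assumption. Some hypothesis is needed in (b); see also [CDSS]. For example, if $\pi_1(x,y)=y$ and $\pi_2(x,y)=y-x^2$, then $(2,1)\in\mathcal D$. But (LW) with $c=(1,\frac12)$ would imply that $u^{-1/2}$ is square integrable near $0$.

Finally, consider the Reiter–Heisenberg group $\mathbb G_{qp}=\mathbb R^{q\times p}\times\mathbb R^p\times\mathbb R^q$. Its horizontal fields are

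$$X_{kl}=\partial_{x_{kl}}-\tfrac12y_l\partial_{t_k},\qquad Y_l=\partial_{y_l}+\tfrac12\sum_kx_{kl}\partial_{t_k},$$

and $Q=qp+p+2q$. As in [MZ], we use Lebesgue measure and identify the quotients with $\{x_{kl}=0\}$ and $\{y_l=0\}$. Call the corresponding exponents $c_{kl}$ and $c_l$. Put

$$K_r=\frac{\pi^{r+1}}{\int_0^\pi\sin^r u\,du}.$$

Then $K_0=1$ and $K_1=\pi^2/2$. Jensen's inequality gives $K_r<K_1^r$ for $r\ge2$.

**Theorem 3.** *On $\mathbb G_{qp}$, (LW) holds if and only if*

$$c_{kl}=\frac{1+\theta_{kl}}{Q-1},\qquad c_l=\frac{1+\sum_k\theta_{kl}}{Q-1}$$

*for a nonnegative $q\times p$ matrix $\theta$ whose rows sum to $1$. One may always take $C=K_1^{q/(Q-1)}$. If the rows of $\theta$ are equal, one may take $C=K_q^{1/(Q-1)}$.*

The main theorem of [MZ] is the single point $\theta_{kl}=1/p$ of this $q(p-1)$-dimensional polytope, with $C^{Q-1}=\pi^{2q}$. Their argument, started from the sharp constant on the first Heisenberg group, would give $(\pi^2/2)^q$. Theorem 3 gives $K_q\sim\pi^q\sqrt{\pi q/2}$.

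To my knowledge these theorems are new, apart from the abelian case and the cases covered by the work cited above. In particular, the case $n=2$ of Theorem 1 falls under [CDSS]. We do not claim that the constants are sharp, and we do not treat endpoints for merely smooth maps.

**Method.** We use the iterated flows of Christ [Ch1] and, following Gressman [Gr], bound integrals of polynomials from below by their derivatives at a point. We do this with arbitrary weights. The result is a pointwise factorization of any probability density, of the kind used in [Gu, CHV].

Each derivative of the Jacobian of the flows costs a factor that lies only in weak $L^1$ on fibres. The main new point is that a flow pattern $i,j,i$ produces one better factor in direction $j$. This one factor absorbs any number of weak ones.

## 2. Three lemmas in one variable

The letters $\phi,\psi,\sigma$ will denote nonnegative functions on $\mathbb R$ of the following three types.

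- **Type I:** $\int\phi\le C$.
- **Type W:** $\psi$ is a sum of at most $C$ terms $|s-z|^{-1}$, with $z\in\mathbb R$.
- **Type S:** $\sigma$ is a sum of at most $C$ terms $|R'|\mathbf 1_{\{|R|\le1\}}$, with $R$ a real rational function of degree at most $C$.

Constants will never depend on the points $z$, on the coefficients of $R$, or on the weights introduced below. Since $\int_{\{|R|\le1\}}|R'|\le2\deg R$, type S implies type I. A function of any of the three types exceeds $\lambda$ on a set of measure at most $C/\lambda$.

**Lemma 1.** *For each integer $r\ge0$, the function $(\sigma\psi^r)^{1/(r+1)}$ is of type I.*

*Proof.* Put $\varepsilon=1/(r+1)$. By subadditivity and translation, it suffices to bound

$$\int_{\{|R|\le1\}}|R'(s)|^\varepsilon|s|^{\varepsilon-1}\,ds$$

for nonconstant $R$. Let $v_k$ be the integral of $|R'|$ over $\{2^k\le|s|<2^{k+1},\ |R|\le1\}$. By Hölder's inequality on each dyadic shell, it suffices to show $\sum_kv_k^\varepsilon\le C$. We know that $v_k\le C$.

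Let $\zeta$ run through the nonzero complex zeros and poles of $R$, with multiplicity. Discard the boundedly many $k$ with $\big|k-\log_2|\zeta|\big|\le3$ for some $\zeta$. The remaining integers form boundedly many intervals.

Fix one such interval. On its shells, each $\zeta$ satisfies either $|\zeta|\le|s|/4$ throughout or $|\zeta|\ge4|s|$ throughout. Factoring $R$, we find $M>0$ and a bounded integer $\nu$, both fixed on the interval, such that on the $k$-th shell

$$|R(s)|\asymp M|s|^\nu,\qquad \left|\frac{sR'(s)}{R(s)}-\nu\right|\le C\eta_k,\qquad \eta_k=\sum_\zeta2^{-|k-\log_2|\zeta||}.$$

If $\nu=0$, then $v_k\le C\eta_k$. If $\nu\ne0$, then $v_k\le CM2^{k\nu}$, and $v_k=0$ unless $M2^{k\nu}\le C$. In both cases, summing geometric series bounds $\sum v_k^\varepsilon$ over the interval. ∎

**Lemma 2.** *Fix $m$. Let $\omega\ge0$ be bounded and compactly supported on $\mathbb R$, with $\int\omega>0$, and put $\|P\|=\int\omega|P|$. There are a function $A>0$ with $\int\omega A\le m+1$, a function $\psi$ of type W and a function $\sigma$ of type S with the following property. For all $s$ outside a finite set, and all real polynomials $P$ of degree at most $m$,*

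$$|P^{(k)}(s)|\le C\|P\|\,A(s)\psi(s)^k\qquad(0\le k\le m), \tag{1}$$

$$|P^{(k)}(s)|\le C\|P\|\,A(s)\sigma(s)\psi(s)^{k-1}\qquad(1\le k\le m,\ \text{if }P(s)=0). \tag{2}$$

*All constants depend only on $m$.*

*Proof.* By Auerbach's lemma there is a basis $P_0,\dots,P_m$ with $\|P_l\|=1$ such that $P=\sum a_lP_l$ implies $|a_l|\le\|P\|$. Put $A=\max_l|P_l|$. Then $\int\omega A\le m+1$. Also $A>0$, because the constant $1$ is a combination of the $P_l$.

Put $R_{lh}=P_l/P_h$ and

$$\sigma=\sum_{l,h}|R_{lh}'|\mathbf 1_{\{|R_{lh}|\le1\}}.$$

Consider the rational functions $P_h^{(r)}$ and $R_{lh}^{(r)}$, for $0\le r\le m$. Let $\psi=\sum_\zeta|s-\operatorname{Re}\zeta|^{-1}$, where $\zeta$ runs with multiplicity through the zeros and poles of those that do not vanish identically. Each function $T$ in this list satisfies $|T'|\le\psi|T|$ off a finite set. Hence $|P_l^{(k)}|\le A\psi^k$, which gives (1).

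Now suppose $P(s)=0$. Choose $h$ with $|P_h(s)|=A(s)$, so that $|R_{lh}(s)|\le1$ for all $l$. Write $P=P_hR$ with $R=\sum_la_lR_{lh}$. Then $R(s)=0$, and

$$|R^{(r)}(s)|\le\|P\|\,\sigma(s)\psi(s)^{r-1}\qquad(1\le r\le m).$$

Leibniz's rule gives (2). ∎

The third lemma is a standard form of Weierstrass preparation with parameters; compare [DD].

**Lemma 3.** *Let $F(y,t)$ be real-analytic near $0\in\mathbb R^N\times\mathbb R$, and let $k\ge0$. There are $m,\delta,C$ such that for each $|y|<\delta$ one can write*

$$F(y,t)=u_y(t)P_y(t)\qquad(|t|<\delta).$$

*Here $P_y$ is a real polynomial of degree at most $m$, and $1/u_y,u_y,u_y',\dots,u_y^{(k)}$ are bounded by $C$.*

*Proof.* Write $F=\sum a_l(y)t^l$. The ring of analytic germs is Noetherian, so the ideal generated by all the $a_l$ is generated by $a_0,\dots,a_m$ for some $m$. Write $F=\sum_{l\le m}a_lt^l+t^{m+1}F^*$.

For every $M$, the germ $F^*$ lies in the ideal $(a_0,\dots,a_m,t^M)$. By Krull's intersection theorem, $F^*=\sum_{l\le m}a_lh_l$ with $h_l$ analytic. Thus $F(y,t)=H(a(y),y,t)$, where $a=(a_0,\dots,a_m)$ and

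$$H(v,y,t)=\sum_{l\le m}v_l\big(t^l+t^{m+1}h_l(y,t)\big).$$

For each unit vector $v$, the function $H(v,0,\cdot)$ vanishes to order at most $m$ at $0$. By Weierstrass preparation, near $(v,0,0)$ the function $H$ is an analytic unit times a polynomial in $t$ of degree at most $m$. Cover the unit sphere by finitely many such neighbourhoods, shrunk so that the units obey the required bounds.

Since $H$ is linear in $v$, this proves the lemma when $a(y)\neq0$. When $a(y)=0$, take $P_y=0$ and $u_y=1$. ∎

## 3. Chains of flows

We treat the *group case* (Theorem 1) and the *local case* (Theorem 2) together. In both, for each $j$ there are volume-preserving analytic coordinates $(\pi_j,s_j)$ in which $X_j=\partial/\partial s_j$.

In the group case these are Malcev coordinates through $\mathbb RX_j$; see [CG, §1.2]. We identify $G$ with $\mathbb R^d$ by the exponential map. Haar measure is then Lebesgue measure, and the flows $x\mapsto x\exp(tX_j)$ are polynomial.

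In the local case, choose $s_j$ with $s_j(0)=0$ and $\det D(\pi_j,s_j)=1$, and take $X_j=\partial/\partial s_j$. Multiplying the fields by nonvanishing functions changes neither $\mathcal N$ nor hypothesis (ii). Indeed, each new bracket $X_w$ is a combination, with function coefficients, of old brackets $X_v$ with $\deg v\le\deg w$ coordinatewise, and conversely. We may assume $\mathcal D\ne\emptyset$. By Dickson's lemma, $\mathcal N$ is the convex hull of finitely many vertices plus $[0,\infty)^n$.

A *$j$-line* is a fibre of $\pi_j$, parametrized by $s_j$. A *vertex* means a vertex of $\operatorname{conv}\mathcal D$ in the group case, and of $\mathcal N$ in the local case.

For a *chain* $(j_1,\dots,j_d)$ put

$$\Psi(x,t)=e^{t_dX_{j_d}}\circ\dots\circ e^{t_1X_{j_1}}(x),\qquad J(x,t)=\det D_t\Psi(x,t).$$

A *certificate of degree $b$* consists of a chain, a multi-index $\beta$, and indices $k_1,\dots,k_r$ with $r\ge0$, such that

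$$X_{k_r}\cdots X_{k_1}\partial_t^\beta J(0,0)\ne0,\qquad b=\sum_{i=1}^d(\beta_i+1)e_{j_i}+\sum_{l=1}^re_{k_l}.$$

Here the fields act on $x$. In the group case $J$ does not depend on $x$, so $r=0$.

**Proposition 4.** *Let $b$ be a vertex.*

*(a) There is a certificate of degree $b$.*

*(b) In the group case, and in the local case under (i) or (ii), for every $j$ with $b_j\ge2$ there is a certificate of degree $b$ whose chain begins with $i,j,i$ for some $i$.*

*In both parts the chain can be chosen to contain every $l$ with $b_l=1$.*

The proof uses a weighted nilpotent approximation, as in [Be], and Krener's argument [K].

*Proof.* Choose $\tau\in\mathbb R^n$, with entries linearly independent over $\mathbb Q$, such that $b$ minimizes $\tau\cdot b'$ over $b'\in\mathcal D$. In the local case take all $\tau_j>0$. An object of degree $a\in\mathbb Z^n$ is said to have *weight* $\tau\cdot a$. The weight determines the degree.

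Choose words $w_1,\dots,w_d$ of total degree $b$ such that the fields $Y_k=X_{w_k}$ form a basis at $0$. Let $\lambda_k$ be the weight of $w_k$. Minimality and basis exchange give, for every word $w$,

$$X_w(0)\in\operatorname{span}\{Y_k(0):\lambda_k\le\tau\cdot\deg w\}. \tag{3}$$

Use coordinates $z$ defined by $x=e^{z_dY_d}\circ\dots\circ e^{z_1Y_1}(0)$. Then $\partial_z^\gamma f(0)=Y^\gamma f(0)$, where $Y^\gamma=Y_1^{\gamma_1}\cdots Y_d^{\gamma_d}$. Give $z_k$ degree $\deg w_k$, and give $\partial_{z_k}$ the opposite degree.

*Step 1: the homogeneous model.* Let $v_1,\dots,v_r$ be words of total weight $\mu$. We claim that the functional $f\mapsto X_{v_1}\cdots X_{v_r}f(0)$ is a linear combination of the functionals $\partial_z^\gamma f(0)$ with $\gamma\cdot\lambda\le\mu$.

Use induction on $r$. By the Jacobi identity, interchanging adjacent factors produces only products with fewer factors and the same weight. By (3), the leftmost factor can be replaced by a combination of fields $Y_k$ of no larger weight. Move each factor to the left in turn, replace it, and then sort the factors. This proves the claim.

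In particular, $\partial_z^\gamma(X_jz_k)(0)=Y^\gamma X_jz_k(0)$ vanishes unless $\gamma\cdot\lambda+\tau_j\ge\lambda_k$. So every term in the Taylor series of $X_j$ has weight at least $-\tau_j$. Let $\hat X_j$ be the part of weight exactly $-\tau_j$. It is a polynomial vector field, homogeneous of degree $-e_j$.

It follows that all terms of $X_w$ have weight at least $-\tau\cdot\deg w$. The part of exactly that weight is the corresponding bracket $\hat X_w$ of the $\hat X_j$. Hence $\hat Y_k:=\hat X_{w_k}$ satisfies $\hat Y_k(0)=\partial_{z_k}$.

*Step 2: Jacobians.* Define $\hat\Psi$ and $\hat J$ from the fields $\hat X_j$, in the coordinates $z$. We show that any chain with $\hat J\not\equiv0$ yields a certificate of degree $b$.

Give $t_i$ degree $e_{j_i}$. The Taylor series of $f\circ\Psi$ is $e^{t_1X_{j_1}}\cdots e^{t_dX_{j_d}}f$, where the exponentials are series of differential operators. So all terms of $z_k\circ\Psi$ have weight at least $\lambda_k$. The part of weight $\lambda_k$ is the polynomial $\hat\Psi_k$.

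Write $dx=\Delta(z)\,dz$, so that $J=\pm(\Delta\circ\Psi)\det D_t(z\circ\Psi)$. Since $X_j$ preserves volume,

$$X_j\log\Delta=-\sum_k\partial_{z_k}(X_jz_k),$$

and all terms on the right have weight at least $-\tau_j$. For $\gamma\ne0$, therefore, all terms of $Y^\gamma\log\Delta$ have weight at least $-\gamma\cdot\lambda$. So $\partial_z^\gamma\log\Delta(0)=0$ if $\gamma\cdot\lambda<0$. Moreover $\gamma\cdot\lambda\ne0$, by rational independence. Thus every nonconstant term of $\Delta$, and hence of $\Delta\circ\Psi$, has positive weight.

Consequently the part of $J$ of degree $b-\sum_ie_{j_i}$ is $\pm\Delta(0)\hat J$. If the monomial $z^\gamma t^\beta$ occurs in $\hat J$, then $Y^\gamma\partial_t^\beta J(0,0)\ne0$. Expand $Y^\gamma$ into products of the $X_j$, each of degree $\sum_k\gamma_k\deg w_k$. One of these products gives a certificate of degree $b$.

Such a chain contains every $l$ with $b_l=1$. Indeed, exactly one coordinate $z_k$ then has a degree involving $e_l$. For $i\ne l$, a monomial of degree $\deg w_k-e_i$ would have to be divisible by $z_k$, which is impossible. So $\hat X_iz_k=0$ for all $i\neq l$, and a chain omitting $l$ has $\hat J\equiv0$.

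*Step 3: extending chains.* Define $\hat\Psi$ in the same way for shorter sequences $(j_1,\dots,j_r)$. Call the sequence *free* if $\partial_{t_1}\hat\Psi,\dots,\partial_{t_r}\hat\Psi$ are linearly independent over the field $\mathbb R(z,t)$. We claim that a free sequence with $r<d$ has a free extension.

Suppose that every $\hat X_i\circ\hat\Psi$ lies in the span of these $r$ vectors. Then there are vector fields $D_i=\sum_la_{il}(z,t)\partial_{t_l}$, with rational coefficients, such that

$$D_i(f\circ\hat\Psi)=(\hat X_if)\circ\hat\Psi$$

for all polynomials $f$. This relation passes to brackets, so all $d$ vectors $\hat Y_k\circ\hat\Psi$ lie in the span. But they are independent at $(z,t)=0$, a contradiction.

So some $\hat X_i\circ\hat\Psi$ lies outside the span. Appending $i$ gives a free sequence, as one sees by setting $t_{r+1}=0$. Starting from the empty sequence proves (a).

*Step 4: the pattern $i,j,i$.* For the sequence $(i,j,i)$, at $t_1=t_3=0$,

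$$\partial_{t_1}\hat\Psi=\hat X_i+O(t_2),\qquad \partial_{t_2}\hat\Psi=\hat X_j+O(t_2),$$

$$(\partial_{t_1}-\partial_{t_3})\hat\Psi=t_2[\hat X_i,\hat X_j]+O(t_2^2).$$

To prove (b), it therefore suffices to find $i$ such that $\hat X_i,\hat X_j,[\hat X_i,\hat X_j]$ are independent over $\mathbb R(z)$.

Under (i), dependence would make the $\mathbb R(z)$-span of $\hat X_1,\hat X_2$ closed under brackets. That span would contain all the $\hat Y_k$, which is impossible since $d\ge3$.

In the other two cases we first show that if $\hat X_i\ne0$, then the one-letter word $i$ is one of the $w_k$.

- Under (ii), relation (3) forces some $w_k$ with $\lambda_k\le\tau_i$ to contain the letter $i$. Since all entries of $\tau$ are positive, this word is $i$.
- In the group case, (3) is an identity of left-invariant fields: $X_i=\sum_{\lambda_k\le\tau_i}a_kY_k$ with constants $a_k$. Terms with $\lambda_k<\tau_i$ contribute nothing to $\hat X_i$. So $\lambda_k=\tau_i$ for some $k$, and $w_k=i$.

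Call the corresponding coordinate $\xi_i$. By homogeneity, $\hat X_l\xi_i=\delta_{li}$.

If $b_j\ge2$, then $j$ occurs in some $w_k$ of length at least two. Since $\hat Y_k\ne0$, we have $[\hat X_i,\hat X_j]\ne0$ for some $i$. This bracket annihilates $\xi_i$ and $\xi_j$, so the three fields are independent. ∎

## 4. Factorization of densities

In the group case, let $U$ be any ball centred at $0$ and put $\delta=\infty$. No constant will depend on $U$.

In the local case, first choose $\delta\in(0,1)$ small enough for the finitely many certificates that we use. Then choose a small ball $U$, centred at $0$, on which every $|s_j|<\delta/2$. By adding the term $|s|^{-1}$, we may assume in this case that every function of type W is at least $1$ on $U$.

In both cases, two points of $U$ on the same $j$-line differ by a flow time less than $\delta$. Functions on $U$ are extended by zero.

**Proposition 5.** *Fix a certificate. For every bounded Borel probability density $\rho$ on $U$ there are nonnegative Borel functions $g_1,\dots,g_d,g_1',\dots,g_r'$ on $U$ such that*

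$$\rho\le C\,g_1\cdots g_d\,g_1'\cdots g_r'\quad\text{a.e.},$$

*and the following hold.*

1. *On each $j_i$-line, $g_i\le C\phi\psi^{\beta_i}$ a.e.*
2. *On each $k_l$-line, $g_l'\le C\psi$ a.e.*
3. *If $d\ge3$ and $j_1=j_3$, then $\beta_2\ge1$, and one may replace the bound on $g_2$ by $g_2\le C\phi\sigma\psi^{\beta_2-1}$.*

*The functions $\phi,\psi,\sigma$ may depend arbitrarily on the factor and on the line. The constants are independent of $\rho$ and of the line.*

*Proof.* Put $F_d=J$ and $F_{i-1}=\partial_{t_i}^{\beta_i}F_i|_{t_i=0}$. Thus $F_i$ is a function of $(x,t_1,\dots,t_i)$.

Call step $i=2$ *special* if $j_1=j_3$. In that case, at $t_2=0$ the map $\Psi$ depends on $t_1,t_3$ only through their sum. So $J$ and $F_2$ vanish at $t_2=0$, which forces $\beta_2\ge1$.

For a polynomial $P$, put

$$[P]_k=|P^{(k)}(0)|\ \text{ in the group case},\qquad [P]_k=\max_{l\le k}|P^{(l)}(0)|\ \text{ in the local case}.$$

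There is $m\ge\max_i\beta_i$ with the following property. For all $x\in U$ and $t_1,\dots,t_{i-1}\in(-\delta,\delta)$, some polynomial $P$ of degree at most $m$ satisfies

$$|P(t_i)|\le C|F_i|\quad(|t_i|<\delta),\qquad |F_{i-1}|\le C[P]_{\beta_i}. \tag{4}$$

In the group case take $P=F_i$, and in the local case use Lemma 3. At a special step, (4) implies $P(0)=0$.

*The weights.* Put $\omega_d=\rho$. For $i=d,\dots,1$ and $x\in U$ define

$$\omega_{i-1}(x)=\inf_P\int_{-\delta}^{\delta}\omega_i(e^{tX_{j_i}}x)\,|P(t)|\,dt. \tag{5}$$

The infimum is over real polynomials of degree at most $m$ with $[P]_{\beta_i}=1$. At a special step we also require $P(0)=0$.

The infimum can be taken over a countable dense set, so $\omega_{i-1}$ is Borel. The choice $P=t^{\beta_i}/\beta_i!$ shows that it is bounded. Put $g_i=\omega_i/\omega_{i-1}$ where $\omega_{i-1}>0$, and $g_i=0$ elsewhere.

Consider a $j_i$-line on which $\omega_i$ is not a.e. zero. Apply Lemma 2 to the restriction of $\omega_i$ and to the polynomials $P(\cdot-s)$. At almost every point of the line in $U$, estimate (1) gives

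$$1\le C\omega_{i-1}A\psi^{\beta_i}.$$

At a special step, (2) gives $1\le C\omega_{i-1}A\sigma\psi^{\beta_i-1}$. In particular $\omega_{i-1}>0$ at these points. The stated bounds on $g_i$ follow with $\phi=\omega_iA$. On the remaining lines $\omega_i=g_i=0$ a.e. Thus $\omega_i=g_i\omega_{i-1}$ a.e., and

$$\rho=g_1\cdots g_d\,\omega_0\quad\text{a.e.} \tag{6}$$

*The bound on $\omega_0$.* Fix $x\in U$. Put $x_i=e^{t_iX_{j_i}}\circ\dots\circ e^{t_1X_{j_1}}(x)$ and

$$I_i=\int_{(-\delta,\delta)^i}\omega_i(x_i)\,|F_i|\,dt_1\cdots dt_i,\qquad I_0=\omega_0(x)|F_0(x)|.$$

By (4) and (5),

$$\omega_{i-1}(x_{i-1})|F_{i-1}|\le C\int_{-\delta}^\delta\omega_i(x_i)|F_i|\,dt_i.$$

This also holds, trivially, if $x_{i-1}\notin U$. Hence $I_0\le CI_d$. By the area formula,

$$I_d=\int\rho(x')\,\#\{t\in(-\delta,\delta)^d:\Psi(x,t)=x',\ J(x,t)\ne0\}\,dx'.$$

The solutions counted here are isolated, and their number is bounded uniformly in $x$ and $x'$. In the group case this is Bézout's theorem. In the local case it follows from Gabrielov's theorem that the fibres of a compact semianalytic set under a linear projection have a uniformly bounded number of connected components [BM, §3]. We apply it to the graph of $\Psi$ over a closed box. Therefore

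$$\omega_0|F_0|\le C\quad\text{on }U. \tag{7}$$

In the group case $F_0$ is a nonzero constant, and (6) and (7) finish the proof.

In the local case put $H_0=F_0$ and $H_l=X_{k_l}H_{l-1}$. By the definition of a certificate, $|H_r|\ge1/C$ on a small enough $U$. So none of the analytic functions $H_l$ vanishes identically. Put $g_l'=|H_l/H_{l-1}|$, with value $0$ where $H_{l-1}=0$. Then

$$1/|F_0|\le Cg_1'\cdots g_r'\quad\text{a.e.}$$

Lemma 3, applied to $H_{l-1}$ in the coordinates $(\pi_{k_l},s_{k_l})$, shows that on each line either $g_l'=0$ or $g_l'\le C+|P'/P|\le C\psi$ a.e. Together with (6) and (7), this completes the proof. ∎

## 5. Proofs of Theorems 1 and 2

### The strong-type inequalities

Assume we are in the group case, or in the local case under (i) or (ii). Say that $b$ has the *factorization property* if every bounded Borel probability density $\rho$ on $U$ satisfies

$$\rho\le C\prod_{j:\,b_j>0}u_j^{\,b_j}\quad\text{a.e.}, \tag{8}$$

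with Borel functions $u_j\ge0$ whose integral over every $j$-line is at most $C$.

Let $b$ be a vertex. For each $j$ with $b_j\ge2$, take a certificate from Proposition 4(b). If there is no such $j$, take one certificate from Proposition 4(a). Let $N$ be the number of certificates chosen.

Multiply the $N$ inequalities given by Proposition 5, and let $\Phi_j$ be the product of all the factors belonging to direction $j$. Then $\rho^N\le C\prod_j\Phi_j$. On each $j$-line, $\Phi_j$ is bounded a.e. by a constant times a product of exactly $Nb_j$ functions of types I, W and S.

- If $b_j=1$, all these functions are of type I. Indeed, in each certificate $j$ occurs in the chain, and this uses up its whole degree.
- If $b_j\ge2$, one of them is of type S. Suppose $r$ of them are of type W, and bound each of these by their sum $\psi$. By Lemma 1, $\sigma\psi^r$ is a product of $r+1$ functions of type I.

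In both cases Hölder's inequality shows that $u_j=\Phi_j^{1/(Nb_j)}$ has bounded line integrals. So every vertex has the factorization property.

By weighted geometric means and Hölder's inequality, the property passes to convex combinations. In the local case it also survives increasing any $b_j$, because the constant function $1$ on $U$ has bounded line integrals. So it holds on all of $\operatorname{conv}\mathcal D$ in the group case, and on all of $\mathcal N$ in the local case.

To deduce (LW) with $c=c(b)$, we may discard the indices with $b_j=0$, which carry $L^\infty$ norms. We may also assume that the $f_j$ are bounded and Borel, with $\|f_j\|_{1/c_j}=1$. Put $F=\mathbf 1_U\prod_jf_j\circ\pi_j$ and $Z=\int F$, and suppose $Z>0$. Applying (8) to $\rho=F/Z$ gives

$$F=F^{1-1/|b|}(Z\rho)^{1/|b|}\le CZ^{1/|b|}\prod_j\big((f_j\circ\pi_j)^{1/c_j}\,u_j\big)^{b_j/|b|}.$$

Integrating first along $j$-lines shows that $\int(f_j\circ\pi_j)^{1/c_j}u_j\le C$. By Hölder's inequality, $Z\le CZ^{1/|b|}$. Since $|b|\ge d\ge2$, we obtain $Z\le C$.

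This proves Theorem 2(b). Letting $U$ increase to $G$ proves sufficiency in Theorem 1.

### Theorem 2(a)

Let $E_j\subset\pi_j(U)$ be Borel sets, and suppose that $E=U\cap\bigcap_j\pi_j^{-1}E_j$ has positive measure. Put $\alpha_j=|E|/|E_j|\le1$.

For a vertex $b$, apply Propositions 4(a) and 5 to $\rho=\mathbf 1_E/|E|$. We get $\rho\le C\prod_j\Phi_j$, where on each $j$-line $\Phi_j$ is bounded by a constant times a product of $b_j$ functions of types I, W and S. For $b_j>0$ and $M>0$, the set $\{\Phi_j>(M/\alpha_j)^{b_j}\}$ therefore meets each $j$-line in measure at most $C\alpha_j/M$. So it meets $E$ in measure at most $C|E|/M$.

For a large constant $M$, a subset of $E$ of positive measure avoids all these sets. Hence

$$\prod_j\alpha_j^{b_j}\le C|E|.$$

This inequality passes to convex combinations of vertices and, since $\alpha_j\le1$, to all $b\in\mathcal N$. It rearranges to $|E|\le C\prod_j|E_j|^{c_j}$, with $c=c(b)$. ∎

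### Necessity in Theorem 1

We use the standard test sets, as in [TW, S1]. For $\alpha\in(0,\infty)^n$, let $B$ be the convex hull in the Lie algebra of the vectors $\pm\alpha^{\deg w}X_w$. Only finitely many of these are nonzero. Uniformly in $\alpha$,

$$|B|\asymp V(\alpha):=\max_{b\in\mathcal D}\alpha^b,\qquad [B,B]\subset CB.$$

The Baker–Campbell–Hausdorff formula gives $\exp B\cdot\exp B\subset\exp(CB)$. So every $j$-line that meets $\exp B$ meets $\exp(CB)$ in length at least $\alpha_j$. Hence $|\pi_j(\exp B)|\le CV(\alpha)/\alpha_j$.

Testing (LW) on the indicators of these projections gives $\alpha^c\le CV(\alpha)^{|c|-1}$. Take $\alpha_j=e^{T\tau_j}$ and let $T\to\infty$. We obtain

$$\tau\cdot c\le(|c|-1)\max_{b\in\mathcal D}\tau\cdot b\qquad\text{for all }\tau\in\mathbb R^n.$$

The choice $\tau=(1,\dots,1)$ forces $|c|>1$. By the separation theorem, $b=c/(|c|-1)$ lies in $\operatorname{conv}\mathcal D$, and $c=c(b)$. ∎

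## 6. Proof of Theorem 3

Up to sign, the only nonzero brackets are $[X_{kl},Y_l]=\partial_{t_k}$. A basis of brackets therefore consists of all the horizontal fields and, for each $k$, one bracket $\pm[X_{k\ell(k)},Y_{\ell(k)}]$. Here $\ell:\{1,\dots,q\}\to\{1,\dots,p\}$ is an arbitrary map. The degree of this basis is

$$b_{kl}=1+\mathbf 1_{\ell(k)=l},\qquad b_l=1+r_l,\qquad r_l=\#\ell^{-1}(l).$$

Theorem 1 now gives the stated range of exponents.

For the constants we use the entropy method of [Z, MZ], but start from the X-ray transform in $\mathbb R^{r+1}$ instead of the plane. A related combination of a higher-dimensional Radon estimate with Euclidean inequalities on fibres appears in [H].

**Entropy.** Let $h=-\int\rho\log\rho$ denote differential entropy. We consider only random vectors $Z$ with bounded, compactly supported density, so that all entropies below are finite. The duality of [CC], in the form given in [MZ, §2.4], says that an inequality of the form (LW) is equivalent to

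$$h(Z)\le\sum_jc_jh(\pi_jZ)+\log C\quad\text{for all such }Z.$$

Put $a_j=h(Z)-h(\pi_jZ)=h(s_j\mid\pi_jZ)$. For $c=c(b)$ the condition reads

$$\sum_jb_ja_j\le h(Z)+(|b|-1)\log C. \tag{9}$$

We also use the following consequence of the chain rule:

$$\sum_ih\big(Z_i\mid (Z_k)_{k\ne i},W\big)\le h\big((Z_i)_i\mid W\big). \tag{10}$$

**The X-ray inequality.** For $r\ge1$, the X-ray transform on $\mathbb R^{r+1}$ is bounded from $L^{(r+2)/2}$ to $L^{r+2}$, and $f_0(z)=(1+|z|^2)^{-1}$ is an extremizer. This sharp form is due to Drouot [Dr], and for $r=1$ to Christ [Ch2].

For $\xi,u\in\mathbb R^r$ put $Tf(\xi,u)=\int f(y,u+y\xi)\,dy$. Arc length on this line is $(1+|\xi|^2)^{1/2}dy$. The invariant measure on unoriented lines is $(1+|\xi|^2)^{-(r+2)/2}d\xi\,du$. So $\|Tf\|_{r+2}$ equals the $L^{r+2}$ norm of the X-ray transform of $f$.

The integral of $f_0$ over a line at distance $D$ from the origin is $\pi(1+D^2)^{-1/2}$. Thus

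$$\|Tf_0\|_{r+2}^{r+2}=\pi^{r+2}\,\frac{|S^r|}{2}\,\frac{|S^{r+1}|}{2\pi},\qquad \int f_0^{(r+2)/2}=\frac{|S^{r+1}|}2.$$

It follows that $\|T\|^{r+2}=\pi^{r+1}|S^r|/|S^{r+1}|=K_r$. The operator $\mathbf R$ of [MZ] counts each planar line twice, so $\|\mathbf R\|_{3/2\to3}^3=2K_1=\pi^2$. This gives the value of their constant quoted in §1.

Apply entropy duality to the form $\int f(y,w)g(\xi,w-y\xi)\,d\xi\,dy\,dw$. For a random vector $(\xi,y,w)\in\mathbb R^r\times\mathbb R\times\mathbb R^r$ it gives

$$2h(\xi\mid y,w)+(r+1)\,h(y\mid\xi,w-y\xi)\le h(\xi,y,w)+\log K_r. \tag{11}$$

For $r=0$ this is an identity.

**Splitting into blocks.** Fix $\ell$, and make the volume-preserving change of variables

$$w_k=t_k+\tfrac12x_{k\ell(k)}y_{\ell(k)}-\tfrac12\sum_{l\ne\ell(k)}x_{kl}y_l.$$

In the coordinates $(x,y,w)$,

$$X_{k\ell(k)}=\partial_{x_{k\ell(k)}},\qquad Y_l=\partial_{y_l}+\sum_{k:\,\ell(k)=l}x_{kl}\partial_{w_k}.$$

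Split $Z$ into $x'=(x_{kl})_{l\ne\ell(k)}$ and the blocks $Z_l=(\xi^l,y_l,w^l)$, where $\xi^l=(x_{kl})_{\ell(k)=l}$ and $w^l=(w_k)_{\ell(k)=l}$. Let $W_l$ consist of $x'$ and all blocks other than $Z_l$. The form of the fields and (10) give

$$\sum_{k:\,\ell(k)=l}a_{kl}\le h(\xi^l\mid y_l,w^l,W_l),\qquad a_l=h(y_l\mid\xi^l,w^l-y_l\xi^l,W_l).$$

Applying (11) conditionally on $W_l$, we get

$$2\sum_{k:\,\ell(k)=l}a_{kl}+(r_l+1)a_l\le h(Z_l\mid W_l)+\log K_{r_l}.$$

The projection along $X_{kl}$ determines all the other entries of $x$. Conditioning reduces entropy, so (10) also gives

$$\sum_{(k,l):\,l\ne\ell(k)}a_{kl}\le h(x').$$

Finally, $h(x')+\sum_lh(Z_l\mid W_l)\le h(Z)$, again by (10). Adding these inequalities yields

$$\sum_{k,l}b_{kl}a_{kl}+\sum_lb_la_l\le h(Z)+\sum_l\log K_{r_l}.$$

Average this over a random map $\ell$ with $\mathbb P(\ell(k)=l)=\theta_{kl}$. Since $\prod_lK_{r_l}\le K_1^q$, we obtain (9) with $C^{Q-1}=K_1^q$. If the rows of $\theta$ are equal, we can average over constant maps $\ell$ only. For these $\prod_lK_{r_l}=K_q$, and we obtain (9) with $C^{Q-1}=K_q$. ∎
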